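\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title[Breakdown of CMC Foliations]{On the Breakdown of CMC Foliations for the Einstein-Maxwell Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The CMC conjecture asserts that an expanding, spatially compact constant mean curvature foliation can be continued until its mean curvature reaches zero. We show that it is false for the source-free Einstein-Maxwell equations in $1+3$ dimensions, for smooth data on any closed oriented hyperbolic $3$-manifold. The obstruction is a smooth self-similar solution. It is a thin ring of light, held together by its own gravity, which leaks radiation and shrinks to a curvature singularity in finite time.
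\end{abstract}

\maketitle

\section{Introduction}

A breakdown criterion describes what must go wrong when a solution cannot be continued. It does not say whether this ever happens. In the constant mean curvature (CMC) gauge, time is the mean curvature $\trace k$ of the slices, negative for expanding slices, and the underlying question is the following:
\begin{itemize}
\item[] {\it Can every expanding, spatially compact CMC foliation of a smooth solution of the Einstein equations be continued up to time $0$?}
\end{itemize}
The affirmative statement is the \emph{CMC conjecture}; see \cite{and,me,ren}. Shao \cite[Sec.~1.4]{shao} states it as an open problem for vacuum, Einstein-scalar, and Einstein-Maxwell (E-M) spacetimes. We disprove it in the E-M case.

\subsection{Earlier Results}

Klainerman and Rodnianski \cite{kr} proved that a vacuum CMC foliation continues as long as $k$ and the gradient of the logarithm of the lapse are bounded. Wang \cite{wang} weakened this to an $L^1_tL^\infty_x$-bound. Shao \cite{shao} proved the criterion of \cite{kr} for scalar and Maxwell fields, assuming also a uniform bound on the matter field.

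The conjecture is known to fail for dust \cite{ir}, which can become singular even without gravity. For fundamental fields, a counterexample requires a singularity that forms from smooth data and that the slices cannot avoid. The naked singularities of Christodoulou \cite{chr}, Rodnianski and Shlapentokh-Rothman \cite{rsr}, and Zheng \cite{zheng} have data of limited regularity. Smooth self-similar singularities have been constructed in spherical symmetry for wave maps \cite{bw}, the scalar field \cite{rt}, and perfect fluids \cite{ghj}. This route is closed for the E-M equations, which have no spherically symmetric dynamics.

\subsection{Einstein-Maxwell Spacetimes}

Our main results are as follows.

\begin{theorem}\label{thm.cmc}
Every closed oriented hyperbolic $3$-manifold carries smooth E-M initial data with $\trace k\equiv-3$ whose maximal globally hyperbolic development has no spacelike Cauchy hypersurface with $\trace k>-1/2$ everywhere. In particular, its CMC foliation breaks down at a time $t_1\le-1/2$.
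\end{theorem}

\begin{theorem}\label{thm.ss}
The source-free E-M equations have smooth solutions on
\[ \mc M=\{(T,X)\in\R^{1+3}\mid T\le\tfrac34|X|\}\setminus\{O\},\qquad O=(0,0), \]
for which the dilations about $O$ are homotheties and $\partial\mc M$ is spacelike. The invariant $R^{\alpha\beta}R_{\alpha\beta}$ blows up like $|T|^{-4}$ along a timelike curve of finite length ending at $O$.
\end{theorem}

These solutions are smooth across the past light cone of $O$. They contain spacelike cones through $O$ of positive expansion, and this is what stops the foliation.

The physical idea is due to Wheeler \cite{wheeler}; see also Ernst \cite{ernst}. Counter-rotating beams of light attract each other and can form a toroidal \emph{geon}, which loses energy by tunnelling. The equations are scale invariant, so a geon that keeps its shape loses mass at a constant rate and disappears in finite time. We construct an exact solution with this behavior. The Maxwell field has a single frequency and helicity, so its phase drops out of the energy-momentum tensor, as for the non-inheriting fields of \cite{tod}.

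\subsection{Extensions and Open Problems}

We do not settle the vacuum conjecture, where the oscillations would belong to the metric itself. We also do not continue our solutions to the future light cone of $O$, so we make no claim about null infinity. The examples are presumably unstable, and the conjecture for generic data remains open.

\section{Notations and Preliminaries}

\subsection{Homogeneous Fields}

Let $\eta$ be the Minkowski metric. Fix a smooth nondecreasing $\zeta$ with $\zeta(r)=0$ for $r\le20$ and $\zeta(r)=r$ for $r\ge21$. For small $v>0$, set
\[ X=e^{-vt}x,\qquad T=e^{-vt}\bigl(\zeta(r)-v^{-1}\bigr),\qquad r=|x|. \]
Then $\mc M=\R_t\times\{r\le4/v\}$, and $\partial_t$ generates the dilations. The Minkowski past cone of $O$ is $\{vr=1/2\}$.

A tensor is \emph{homogeneous} of a given degree if its components in the coordinates $(T,X)$ are. We identify it with these components at $t=0$, viewed as functions of $x$. Metrics have degree $0$. We use the following notations:
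\begin{itemize}
\item $(\rho,\varphi,z)$ are cylindrical coordinates for $x$, and $y=(\rho-1,z)$.
\item $\bar u$ is the average of a tensor $u$ over all rotations about the $z$-axis.
\item $\|u\|_{n,\varrho}$ is the $H^n$-norm of $u(\varrho\,\cdot)$ on $\{1\le|x|\le2\}$.
\item $\delta=10^{-10}$, $\delta_n=\delta$ for $n\le3$, and $\delta_n=20^{n-3}\delta$ for $4\le n\le9$.
\item $\ell=(T^2+|X|^2)^{1/2}$.
\end{itemize}

Maxwell fields are real parts of complex self-dual $2$-forms
\[ F=e^{-i\lambda t}(dt\wedge E+B),\qquad \lambda=\omega-iv,\quad \omega>0, \]
where $E$ and $B$ are forms in $x$. We choose the orientation so that $B=i*E$ in flat space when $v=0$ and $r\le20$. The Maxwell equations read $dE+i\lambda B=0$. The energy-momentum tensor $Q[F]$ of $\re F$ is Hermitian in $F$. Hence it is homogeneous of degree $-2$, like the Ricci tensor.

\subsection{Linear Equations on the Cone}

The next lemma is a simple case of the Fredholm theory across horizons of \cite{vasy,warnick}.

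\begin{lemma}\label{thm.fred}
Let $g$ be a smooth homogeneous metric. Suppose $dT$ is uniformly timelike, $\partial_t$ is timelike for $vr\le1/3$, and $\|g-\eta\|_{9,\varrho}$ is small for $\varrho\ge10$. Let $P$ be $g^{\alpha\beta}\partial_{\alpha\beta}$ plus homogeneous lower-order terms which are small for $vr\ge1/4$, acting on fields of degree $0$ or $-1$.
\begin{enumerate}
\item On $\{vr\ge1/4\}$, rescaled to unit size, we have for $2\le n\le9$
\[ \|u\|_{H^n(vr\ge1/3)}\lesssim\|Pu\|_{H^{n-1}}+\|u\|_{L^2}. \]
\item The operators $P$ and $F\mapsto dE+i\lambda B$ are Fredholm of index zero. Solutions with smooth right-hand side are smooth.
\item On functions of degree $0$, the map $(u,c)\mapsto\Box_\eta(u+c\log\ell)=S$ is onto, and its kernel consists of the constants $u$. Suppose $u$ has mean zero on $\{1\le vr\le2\}$, $S$ is supported in $r\ge2$, and $\|S\|_{1,\varrho}\le\varrho^{-1-2+\delta}$. Then, uniformly in $v$,
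\[ |u|\lesssim\langle r\rangle^{-1+\delta},\qquad |c|\lesssim v^{1-\delta}. \]
In degree $-1$, $\Box_\eta$ is invertible, with the same bound on $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The dilates of the spacelike ball $\Gamma=\{T=\frac45\langle X\rangle-1\}\cap\mc M$ foliate $\mc M$, and energy flows out through $\partial\mc M$. If $u$ has degree $\alpha$, then
\[ \|\partial^nu\|_{L^2(a\Gamma)}=a^{\re\alpha+3/2-n}\|\partial^nu\|_{L^2(\Gamma)}. \]
Cut $u$ off inside $\{1/4\le vr\le1/3\}$, where the equation in $x$ is elliptic. For $a<1$, the energy inequality bounds the left side by $Ca^{-n/10}\|\partial^nu\|_{L^2(\Gamma)}$, plus source and lower-order terms. Taking $a$ small gives (1). The same argument applies to the Maxwell equations for $n\ge1$, since there $\re\alpha=-1$. It also shows that the Duhamel series for the cut-off solution converges in every Sobolev space containing the source. This gives smoothness.

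Together with ellipticity for $vr\le1/3$, these estimates show that
\begin{gather*}
P:\{u\in H^n\mid Pu\in H^{n-1}\}\to H^{n-1},\\
\{F\in H^n\mid dE,dB\in H^n\}\to\{J\in H^n\mid dJ\in H^n\}
\end{gather*}
are semi-Fredholm. They remain so, on the same domains, as the real part of the degree decreases. When it is very negative, Duhamel's formula from $t=-\infty$ inverts them. This proves (2).

If $u+c\log\ell$ solves the flat wave equation, the energy argument shows that its second derivatives vanish. So $c=0$ and $u$ is constant. Likewise there is no kernel in degree $-1$. By (2), this gives the solvability in (3). For the bound, first solve the Dirichlet problem on $\{vr\le1/4\}$, whose Green function obeys the Newtonian bounds. Cutting off this solution leaves a source supported in $vr\simeq1$. After rescaling, the remaining problem does not depend on $v$.
\end{proof}

\subsection{The Ground State}

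On $\R^2$, with variable $Y$, consider the functional
\[ \int|\nabla u|^2+\frac12\iint\log|Y-Y'|\,u(Y)^2u(Y')^2,\qquad \int u^2=1. \]
By \cite[Thm.~3.1]{stubbe}, it has a positive, radially decreasing minimizer $u_*$ in the space $\mc X=H^1\cap L^2(\log(2+|Y|)\,dY)$. With $U=\log*u_*^2$, this satisfies $(-\Delta+U)u_*=e_*u_*$, and it decays faster than any exponential.

Fix a radial $\phi\in C_c^\infty(\R^2)$ with $\phi\ge0$ and $\phi\not\equiv0$. Set $\chi=Y_1\phi$, so that $\int u_*^2\,\partial_1\chi>0$. Write $\check u(Y_1,Y_2)=u(Y_1,-Y_2)$. The following is a variant of the nondegeneracy theorem of \cite{bcv}.

\begin{lemma}\label{thm.ground}
There is a neighborhood of $(u_*,e_*,0)$ in $\mc X\times\R^2$ which, for every $\theta\in[0,1]$, contains no other solution $(u,e,\beta)$ of
\[ -\Delta u+\bigl(U+\theta\log*(\check u^2-u_*^2)+\beta\chi\bigr)u=eu,\qquad \int u^2=1,\qquad\int\chi u^2=0. \]
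\end{lemma}

\begin{proof}
The linearization is Fredholm, so it suffices to show that it is injective. Put $L=-\Delta+U-e_*\ge0$ and $\mathsf Ka=-2u_*\log*(u_*a)$. Then $\mathsf K\ge0$ on $u_*^\perp$. An element $(a,\dot e,\dot\beta)$ of the kernel satisfies
\[ La-\theta\mathsf K\check a=\dot eu_*-\dot\beta\chi u_*,\qquad a\perp u_*,\quad a\perp\chi u_*. \]
The part of $a$ that is odd in $Y_2$ is annihilated by $L+\theta\mathsf K$, so it vanishes. Pairing with $a$ now gives $\langle(L-\mathsf K)a,a\rangle\le0$. By minimality, $L-\mathsf K\ge0$ on $u_*^\perp$. Hence $(L-\mathsf K)a\in\R u_*$.

On the $n$-th angular harmonic, $n\ge1$, the kernel of $\mathsf K$ is positive and decreases with $n$. For $n=1$, the function $-u_*'>0$ is annihilated by $L-\mathsf K$. By Perron-Frobenius, it spans the kernel for $n=1$, and there is no kernel for $n\ge2$.

The radial part of $a$ solves, for some radial $b$,
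\[ \dv\bigl(u_*^2\nabla(a/u_*)\bigr)=u_*^2b,\qquad\Delta b=4\pi u_*a. \]
Scaling provides the solution $2u_*+Y\cdot\nabla u_*$. Subtract a multiple of it so that $a(0)=0$. If $b(0)>0$, then $a/u_*$ and $b$ both increase, which contradicts $\int u_*^2b=0$. The case $b(0)<0$ is the same. So the radial part is a multiple of the scaling solution, and $a\perp u_*$ makes it vanish.

Thus $a\in\R\,\partial_1u_*$. Since $a\perp\chi u_*$, we get $a=0$, and then $\dot e=\dot\beta=0$.
\end{proof}

\section{The Self-Similar Problem}

\subsection{The Model Metric}

Let $m$ be a large integer, the number of wavelengths around the ring. For $\Lambda\in[0.9,1.1]$, define $\sigma$ and $w$ by
\[ \sigma\log(1/w)=\Lambda,\qquad4\sigma m^2w^2e^{\Lambda^2-2\Lambda}=1. \]
Thus $\sigma\simeq1/\log m$ and $mw\simeq\sigma^{-1/2}$. Put $Y=y/w$. Let $\chi_0(|y|)$ be a cutoff equal to $1$ for $|y|\le1/4$ and to $0$ for $|y|\ge1/2$. Define
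\begin{gather*}
V=\chi_0\cdot(\sigma U(Y)-\Lambda),\qquad\nu=-\Lambda V-\tfrac12V^2,\\
g_0=-e^{2V}dT^2+e^{-2V}\rho^2d\varphi^2+e^{2\nu}|dy|^2,\\
Q_0=2\pi\sigma w^{-2}\chi_0\,u_*(Y)^2e^{-2\nu}\bigl(e^{2V}dT^2+e^{-2V}\rho^2d\varphi^2\bigr).
\end{gather*}
These formulas prescribe Cartesian components at $t=0$, with $dx$ standing for $dX$. We use the weights
\[ d=(|y|^2+w^2)^{1/2},\qquad s=\sigma\log(2d/w). \]
In weights and norms, $\sigma$ and $w$ take their values at $\Lambda=1$. This affects only absolute constants.

We have $\partial g_0=O(\sigma/d)$ and $\partial^2g_0=O(\sigma/d^2)$. Let $g_1$ be the straight metric obtained from $g_0$ by replacing $\rho^2d\varphi^2$ with $d\varphi^2$. Its coordinates are harmonic, and its Ricci tensor is
\begin{equation}\label{eq.ric}
-R^T_T=R^\varphi_\varphi=e^{-2\nu}\Delta V,\qquad R_{ab}=\bigl((\Lambda+V)\Delta V+|\nabla V|^2\bigr)\delta_{ab}-2\partial_aV\partial_bV.
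\end{equation}
The trace-free part of $R_{ab}$ is $O(\sigma^2/d^2)$ and has mean zero on each circle $|y|=\text{const}$. It is therefore a divergence, $\dv O(\sigma^2/d)$, and it remains one after multiplication by a bounded function of $|y|$. The trace part is $O(\sigma^2w/d^3+\sigma)$.

\subsection{Admissible Parameters}

Let $G$ be generated by the rotation $\varphi\mapsto\varphi+\pi/m$ and the half-turn $(\varphi,z)\mapsto(-\varphi,-z)$. All real tensors below are $G$-invariant. The form $F$ is odd under the rotation and even under the half-turn.

We choose constants in this order: $\iota$ small, $N\ge1/(\iota\delta)$, $\kappa$ and $K$ large, $\epsilon_1$ small, $\epsilon$ much smaller, and finally $m$ large. The notation $o(1)$ refers to $m\to\infty$, uniformly in all admissible parameters. Constants are independent of $m$ and $v$. In Section \ref{sec.metric} they are also independent of $\kappa$ and $K$, unless written $C_\kappa$.

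Fix $0<v_0<m^{-N}$. The parameters $(h,\Lambda,e,\beta,v)$, with $h$ a symmetric spacetime $2$-tensor defined for $x\in\R^3$, are \emph{admissible} if
\begin{gather}
\notag|\Lambda-1|\le0.1,\qquad|e-e_*|\le\epsilon_1,\qquad|\beta|\le\epsilon_1,\qquad v_0\le v\le m^{-N},\\
\label{eq.A1}d|\partial h|\le\sigma(\epsilon e^{\kappa s}+Kd^{1/2})\quad\text{for }r\le10,\\
\label{eq.A2}\|h\|_{W^{2,4}(r\le10)}\le m^3,\qquad\|h\|_{n,\varrho}\le K\sigma\varrho^{-1+\delta_n}\quad(2\le n\le9,\ \varrho\ge n).
\end{gather}
They form a convex set, compact in $C^1_{loc}\times\R^4$. Let $\langle h\rangle$ be the least nonnegative number that can replace $\epsilon$ in \eqref{eq.A1}.

We next choose a flat background so that the metric agrees with $g_0$, on average, at the ring. For small $p\in\R^6$, let $\eta_p$ be $1+p_0$ times the pullback of $\eta$ by
\[ (t,\varphi,\rho,z)\mapsto(t,\varphi,\rho,z)+\chi_0\cdot(p_1y_1,\ p_2z,\ p_3+p_4y_1,\ p_5z). \]
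At $y=0$, an axisymmetric $G$-invariant tensor has the six components $TT$, $T\rho$, $\varphi z$, $\varphi\varphi$, $\rho\rho$, $zz$. By the inverse function theorem, a unique small $p=p(h)$ satisfies $\eta_p-\eta+\bar h=0$ there. Set
\[ g=\eta_p+(g_0-\eta)+h. \]
Integrating \eqref{eq.A1} gives $|p|\lesssim e^{2\kappa}\langle h\rangle+K\sigma$ and, for $r\le10$,
\begin{equation}\label{eq.close}
|g-g_0|\lesssim\kappa^{-1}\langle h\rangle(e^{\kappa s}-1)+K\sigma d^{1/2}+|p|d\le C_\kappa\epsilon s.
\end{equation}

\subsection{The Relaxed Equations}

Define
\begin{gather*}
\omega=me^{-2\Lambda}(1+2\sigma e),\qquad\hat g=g-4\beta\sigma e^{-2\Lambda}\chi(Y)\,dT^2,\\
\mathbf j_\pm=\tfrac12e^{\pm im\varphi}(d\rho\mp i\,dz),\qquad\mathbf j=\mathbf j_++\mathbf j_-,\qquad J=\sigma m\,\phi(Y)*\mathbf j,
\end{gather*}
where $*$ is Euclidean. We first look for a $\hat g$-self-dual $F$ and a number $\mu\in\mathbb C$ with
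\begin{equation}\label{eq.M}
dE+i\lambda B=\mu J,\qquad\int E\wedge J=c_J:=\int u_*(Y)\,\mathbf j\wedge J.
\end{equation}
Note that $0<c_J\le1$. Let $Q=\mathsf c\,Q[F]$, computed with $\hat g$, where the constant $\mathsf c>0$ is fixed by $\int_{r\le2}(Q-Q_0)_{TT}\,dx=0$.

Let $\nabla$ be the connection of $\eta_p$, and let $\xi^\mu=g^{\alpha\beta}(\Gamma(g)-\Gamma(\eta_p))^\mu_{\alpha\beta}$. DeTurck's identity reads
\[ -2\ric(g)+\mc L_\xi g=g^{\alpha\beta}\nabla_{\alpha\beta}g+\mc N(g)(\nabla g,\nabla g). \]
For a constant $G$-invariant symmetric tensor $\mathsf C$, put $\vartheta_{\mathsf C}^\mu=\Box_\eta(\mathsf C^\mu_\nu X^\nu\log\ell)$, where $X^0=T$. Then $\mc L_{\vartheta_{\mathsf C}}\eta$ is $\Box_\eta$ applied to the sum of $2\mathsf C\log\ell$ and a field of degree $0$. As in \cite{hv}, this finite-dimensional gauge source removes a cokernel, here that of Lemma \ref{thm.fred}(3). We then look for $(h',\mathsf C)$, with $h'$ of mean zero on $\{1\le vr\le2\}$, such that
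\begin{equation}\label{eq.E}
g^{\alpha\beta}\nabla_{\alpha\beta}h'-\mc L_{\vartheta_{\mathsf C}}g=\mc S:=-2Q-g^{\alpha\beta}\nabla_{\alpha\beta}(g_0-\eta)-\mc N(g)(\nabla g,\nabla g).
\end{equation}
If $h'=h$, this says that
\begin{equation}\label{eq.red}
\ric(g)=Q+\tfrac12\mc L_\Xi g,\qquad\Xi=\xi-\vartheta_{\mathsf C}.
\end{equation}

\subsection{The Main Theorem and an Outline of its Proof}

The precise form of Theorem \ref{thm.ss} is the following.

\begin{theorem}\label{thm.main}
For all large $m$, and for $v_0$ small depending on $m$, there are admissible parameters with $h'=h$, $\mu=0$, $\beta=0$, and $\Xi=0$. For these parameters, $g$ and $F$ are smooth on $\mc M$, $\langle h\rangle=o(1)$, and $E-u_*\mathbf j=o(1)$ in $L^8_{loc}(dY\,d\varphi)$.
\end{theorem}

Sections \ref{sec.maxwell} and \ref{sec.metric} solve \eqref{eq.M} and \eqref{eq.E}. Section \ref{sec.fixed} applies Schauder's theorem. There, the parameter $e$ removes $\re\mu$, and the shrinking speed $v$ removes $\im\mu$ by matching the leakage. The artificial force $\beta$ keeps the beam centered. The depth $\Lambda$ of the potential is then tuned so that this force vanishes.

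We prove the linear estimates for smooth $h$, and they remain valid if $\epsilon$ and $K$ are doubled. Solvability follows from Lemma \ref{thm.fred}(2), and for general $h$ by approximation. The estimates of lowest order give uniqueness. By compactness, the solutions then depend continuously on the parameters.

\section{Estimates for the Maxwell Field}\label{sec.maxwell}

Choose an orthonormal frame depending smoothly and rotation-equivariantly on the components of $\hat g$. Write the electric part of $F$ in this frame as $e^{(v-i\omega)t}f$, with $f(x)\in\mathbb C^3$. The Hermitian matrix $i\hat x\times$, where $\hat x=x/r$, has eigenvalues $1,0,-1$. Split $f=(f_+,f_0,f_-)$ accordingly, into outgoing, radial, and incoming parts. By conformal invariance, we ignore the factor $1+p_0$ in $r\ge2$.

The first two lemmas hold for any smooth solution of the Maxwell equations in $r\ge2$. Let $R=v^{-\iota}$, so that $m\le R^\delta$.

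\subsection{The Wave Zone}

Put $\gamma_0=\delta$ and $\gamma_n=\gamma_{n-1}+2\delta_n$.

\begin{lemma}\label{thm.far}
There is an absolute constant $C_1$ such that, with $A=R^{C_1}\|f\|_{0,R}$, the following hold for $\varrho\ge2R$ and $n\le8$:
\[ \|f\|_{n,\varrho}\lesssim A\varrho^{-1+\gamma_n},\qquad\|(f_0,f_-)\|_{3,\varrho}\lesssim A\varrho^{-7/4},\qquad\bigl\||f_+|^2\bigr\|_{2,\varrho}\lesssim A^2\varrho^{-2}. \]
\end{lemma}

\begin{proof}
Let $Z=r\partial_r$, let $\Omega$ denote the Lie derivatives along rotations, and let $\partial_b$ denote either. Put $D=v-i\omega+vZ$ and $\Pi=\diag(0,1,2)$. On $f$, the derivatives $\partial_T$ and $\partial_X$ act as $D$ and $\partial_x-\hat xD$. So the evolution equations are
\begin{gather*}
Pf:=r\Pi Df+P_0f+\mc Rf=0,\\
P_0f=\bigl((Z+1)f_+-\nabla_+f_0,\ \ \dv(f_--f_+),\ \ -(Z+1)f_-+\nabla_-f_0\bigr).
\end{gather*}
Here $\nabla_\pm$ and $\dv$ act on the unit sphere, and
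\[ \mc R=-i\omega r\,O(h)+O(h)\partial_b+O(h,\partial_bh), \]
where the first two coefficients are Hermitian. Adding the divergence constraint to the middle row gives, with $\mc R'$ of the same size,
\begin{equation}\label{eq.tan}
(Z+2)f_0+2\dv f_-=\mc R'f.
\end{equation}
Let $\mc C=\diag(1,vr,2vr-1)$, which is positive at $r=4/v$. For a radial weight $\varpi$ with $|Z\varpi|\lesssim\varpi$, and $u$ supported in $r\ge R$, integration by parts yields
\begin{equation}\label{eq.en}
\re\int\varpi\langle Pu,u\rangle\frac{dx}r\ge\int\varpi\Bigl\langle\Bigl(-\frac{vr}2\Pi-\frac{Z\varpi}{2\varpi}\mc C-CR^{-1/2}\Bigr)u,u\Bigr\rangle\frac{dx}r.
\end{equation}

Cut $f$ off within $R<r<2R$. By ellipticity, the resulting errors are $O(A)$. Let $N_n$ be the norm of $\partial_b^{\le n}f$ in $L^2(r^{-2\gamma_n-1}dx)$. Fix $1\le n\le8$, and write $\approx$ for equality up to terms whose norm in this space is
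\[ O(A+N_{n-1}+R^{-1/2}N_n). \]
Since $\omega r\,h$ has size $r^{2\delta_n}$ in $H^{\max(n,3)}$, the Sobolev product rule gives $[\partial_b^n,\mc R]f\approx0$ and $\partial_b^{n-1}\mc Rf\approx0$. The same holds for $\mc R'$.

\emph{Radial derivatives.} We have $(Z-1)r\Pi D=r\Pi DZ$ and $[Z,P_0]=0$. So $u=Z^{n-1}f$ satisfies $Pu\approx0$ and $PZu\approx nP_0u$. By the first row of the system and \eqref{eq.tan},
\[ (P_0+[P_0,\Pi])u\approx(Zu_+-2\nabla_+u_0,\ 2\dv u_-,\ -Zu_-)\approx-Zu. \]
Hence $(P+n)(Z+n\Pi)u\approx0$. Apply \eqref{eq.en} with $\varpi=r^{-2\gamma_n}\varpi_1(vr)$, where $\varpi_1>0$ is nonincreasing, is constant on $[0,0.6]$, and decreases rapidly on $[0.7,4]$. After adding $n$, the matrix in \eqref{eq.en} is positive definite. Thus $Z^nf\approx0$.

\emph{Angular derivatives.} We have $P\Omega^nf\approx0$. With $\varpi=r^{-2\gamma_n}$, \eqref{eq.en} bounds $\Omega^nf_+$ by $\Omega^n(f_0,f_-)$. On the sphere, $\nabla_+$ is elliptic on $f_0$ and $\dv$ is elliptic on $f_-$. So the first row and \eqref{eq.tan} bound $\Omega^n(f_0,f_-)$ by $Z\Omega^{n-1}f$. By interpolation, every mixed derivative is bounded by a small multiple of $\Omega^nf$, plus multiples of $Z^nf$ and $f$. We conclude that $N_n\lesssim A+N_{n-1}$.

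\emph{Order zero.} In the last two rows, solve for the term $-i\omega r\Pi f$. This gives
\begin{equation}\label{eq.good}
\|(f_0,f_-)\|_{n,\varrho}\lesssim\varrho^{-1+\delta_4}\|f\|_{n+1,\varrho},\qquad n\le3.
\end{equation}
Then \eqref{eq.en} gives $N_0\lesssim A+R^{-1/2}N_1$. Hence $N_n\lesssim A$ for all $n\le8$, which proves the first two claims.

Finally, pair the first row with $r^2f_+$ and take the real part. The large diagonal term of $\mc R$ is imaginary and drops out. Every other term contains $f_0$, $f_-$, or a factor $O(h,\partial_bh)$ without the factor $\omega r$. So $\|Z(r^2|f_+|^2)\|_{2,\varrho}\lesssim A^2\varrho^{-1/2}$. Integrating in $r$ gives the third claim.
\end{proof}

\subsection{Virial Estimates}

Define the flux $\mc P(r)=\frac1{2i}\oint_{|x|=r}E^\dagger\wedge E$, where $\dagger$ denotes complex conjugation. Self-duality gives $F\wedge F^\dagger=0$, so $-iE^\dagger\wedge B$ is real. For a solution of \eqref{eq.M}, Stokes' theorem gives
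\begin{equation}\label{eq.flux}
\mc P(r)=v\int_{|x|\le r}(-iE^\dagger\wedge B)-c_J\im\mu,\qquad r\ge2.
\end{equation}
The next lemma bounds the field by its flux, in the spirit of Kato \cite{kato}. Put $R'=v^{-1/4}$ and $\mc B(\varrho)=\sup_{\varrho\le\varrho'\le R'}\varrho'\|f\|_{0,\varrho'}$.

\begin{lemma}\label{thm.virial}
We have $\mc B(3)^2\lesssim\oint_{r=3}|f|^2$. If $\mc B(3)\le1$ and $\mc P(3)\le Cv$, then for every $q$,
\begin{equation}\label{eq.decay}
\mc B(\varrho)^2\lesssim v^{1-\iota}+C_q\,\varrho^{-q}\mc B(3)^2,\qquad3\le\varrho\le R.
\end{equation}
\end{lemma}

\begin{proof}
Work in $3\le r\le2R'$, and put $\varepsilon_r=\sigma^{1/2}r^{-1/2}$. Conservation of momentum has the form
\[ \partial_j\tau_{ij}=O(\varepsilon_r/r)|f|^2,\qquad\tau_{ij}=|f|^2\delta_{ij}-2\re(f_if_j^\dagger)+O(\varepsilon_r)|f|^2. \]
Let $\Phi(r)=\oint\tau_{rr}$. Contracting with $\hat x$ and with $x$, we find
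\begin{align*}
\Phi&=\oint\bigl(|f|^2-2|f_0|^2+O(\varepsilon_r)|f|^2\bigr),& r\Phi'&=\oint\bigl(2|f_0|^2+O(\varepsilon_r)|f|^2\bigr),\\
2\mc P&=\oint\bigl(|f_+|^2-|f_-|^2+O(\varepsilon_r)|f|^2\bigr),&(r\Phi)'&=\oint(1+O(\varepsilon_r))|f|^2.
\end{align*}
So $\Phi$ is almost increasing. At $r=2R'$, Lemma \ref{thm.far} gives $\Phi\le2\mc P+CA^2v^{1/8}$. Also $|\mc P'|\lesssim v\oint|f|^2$, by the computation leading to \eqref{eq.flux}. Since $\iota$ is small, it follows that for $3\le\varrho\le R$ and $\varrho\le r\le2R'$,
\begin{equation}\label{eq.Phi}
\Phi(r)\le2\mc P(3)+Cv\varrho\,\mc B(3)^2+C\varepsilon_\varrho\mc B(\varrho)^2.
\end{equation}
Take $\varrho=3$ and integrate $(r\Phi)'$ from $r=3$. This proves the first claim.

For the second claim we need a lower bound on $\Phi$. For a constant unit vector $\mathbf n$ and a compactly supported field $\psi$, we have
\[ \int\bigl(|\psi|^2-2|\mathbf n\cdot\psi|^2\bigr)\ge-C\omega^{-1}\|\psi\|_{L^2}\|(\curl-\omega)\psi\|_{L^2}. \]
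To see this, use Plancherel's theorem. A vector $\mathbf a$ of positive helicity is null, so $2|\mathbf n\cdot\mathbf a|^2\le|\mathbf a|^2$. The remaining components of $\hat\psi$ are bounded by $\omega^{-1}$ times the Fourier transform of $(\curl-\omega)\psi$.

Apply this to $e^{i\omega\zeta}f$, localized by a quadratic partition of unity to cubes of side $\varrho^{1/2}$ in $\{2\varrho\le r\le4\varrho\}$. We obtain $r_1\in[2\varrho,4\varrho]$ with $\Phi(r_1)\ge-C\varrho^{-1/2}\mc B(\varrho)^2$. Integrating $(r\Phi)'$ from $r_1$ and using \eqref{eq.Phi} gives
\[ \mc B(4\varrho)^2\lesssim v^{1-\iota}+\varrho^{-1/2}\mc B(\varrho)^2. \]
Iteration yields \eqref{eq.decay}.
\end{proof}

\subsection{The Core}

Let $[u]$ denote the $L^4$-average of $u$ over a dyadic shell $\{d\simeq\text{const}\}$ in $r\le20$. By $G$-invariance, this also controls averages over balls of radius comparable to $d$. Define
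\[ \mathsf q=\sup\ \sigma^{-1}w^{-1}d^3\,[\bar Q-Q_0]. \]
Let $L_\pm=e^{\Lambda}\partial_T\pm e^{-\Lambda}\partial_\varphi$ be the limiting null directions along the ring.

\begin{proposition}\label{thm.maxwell}
Problem \eqref{eq.M} has a unique solution, and the following hold.
\begin{enumerate}
\item Every admissible sequence with $m\to\infty$ has a subsequence along which $(\Lambda,e,\beta,\mu)$ converges and $\sigma^{-1}(g-g_0)\to H(Y)$ locally uniformly. Moreover, $E-\tilde u\,\mathbf j_+-\check{\tilde u}\,\mathbf j_-\to0$ in $L^8_{loc}(dY\,d\varphi)$, where
\begin{equation}\label{eq.limit}
\bigl(-\Delta+U-\tfrac14H(L_+,L_+)+\beta\chi-e\bigr)\tilde u=c_\Lambda\mu\phi,\qquad\int\phi\tilde u=\int\phi u_*,
\end{equation}
and $c_\Lambda>0$. With $u=\tilde u/\|\tilde u\|_{L^2}$,
\[ \sigma^{-1}w^2e^{\Lambda^2}\bar Q\to\pi\bigl(u^2L_+^\flat\otimes L_+^\flat+\check u^2L_-^\flat\otimes L_-^\flat\bigr). \]
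\item We have $d^2[Q]\lesssim\sigma w/d$. The number $\mathsf q$ is small if $\epsilon_1$ is, and $\mathsf q\to0$ along sequences for which $u=u_*$.
\item If $v=m^{-N}$, then $\im\mu>0$.
\item If $\im\mu\ge-v$, then \eqref{eq.decay} holds, $\mathsf cA^2\le v^{1-\delta/2}$, and for $3\le n\le9$,
\begin{equation}\label{eq.outer}
\|Q\|_{H^{n-2}(n-1\le r\le20)}+\sup_{\varrho\ge10}\varrho^{3-\delta_n}\|Q\|_{n-1,\varrho}\le\sigma.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a solution of the first equation in \eqref{eq.M}. On $r\le5$, applying the codifferential gives a system of the form
\[ -\partial_i(\hat g^{ij}\partial_jf)+2i\omega\hat g^{0j}\partial_jf+\omega^2\hat g^{00}f=\partial(bf)+b\,\partial f+(\omega b+b^2)f+\mu J'. \]
Here $b$ stands for coefficients of size $O(1+\sigma/d)$, and $J'=O(w^{-2})$ is supported where $J$ is. Since $m|b|\lesssim\sigma^{1/2}w^{-2}$, the terms involving $b$ are negligible at the scale $w^{-2}\simeq\sigma m^2$.

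By symmetry, the $\varphi$-frequencies of $f$ lie within $1$ of the odd multiples of $m$. Write $f=f'+f''$, where $f'$ carries the frequencies near $\pm m$. Since $e^{2\Lambda}>6$, we have on $r\le5$
\[ e^{2V}\rho^{-2}(m-1)^2-e^{-2V}\omega^2\ge m^2(cs-C\sigma). \]
By \eqref{eq.close}, replacing $g_0$ with $\hat g$ costs only a small multiple of $m^2s|f|^2$ and of the kinetic terms.

Let $\psi=w^{-1}\min(|y|,(4-r)_+)$. Pair the system with $e^{2\psi}f$, cut off in $4\le r\le5$. The potential $m^2s\simeq w^{-2}\log(2d/w)$ dominates $|\partial\psi|^2$ for large $|Y|$. We obtain the Agmon estimate
\[ \int_{r\le4}e^{2\psi}\bigl(w^2|\partial_yf|^2+\sigma^{-1}|f''|^2+|f|^2\bigr)\lesssim w^2I^2+m^2\mc B(3)^2, \]
where $I^2=w^{-2}\int_{|Y|\le C}|f|^2+|\mu|^2$. On the other hand, Lemma \ref{thm.virial} and ellipticity bound $\mc B(3)^2$ by $e^{-c/w}$ times the left side. So the last term can be dropped, and
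\begin{equation}\label{eq.small}
\mc B(3)\lesssim e^{-c/w}I.
\end{equation}
In particular, $I=0$ forces $f=0$, by Lemma \ref{thm.far}.

Now take a sequence with $I=1$ and $m\to\infty$. By \eqref{eq.A1}, a subsequence of $\sigma^{-1}(g-g_0)$ converges to some $H$ with $H(0)=0$ and $|\nabla H|\lesssim\epsilon\langle Y\rangle^{-1}$. This limit is axisymmetric, because $mw\to\infty$. Also, $f''\to0$, and the Fourier coefficients of $f'$ are precompact in $L^2(dY)$.

Dividing \eqref{eq.M} by $m$ shows that the limiting polarizations are $\mathbf j_\pm$. The half-turn shows that their amplitudes are $\tilde u$ and $\check{\tilde u}$. For a static metric, \eqref{eq.M} reads $(\curl-\omega)E=\mu*J$ in the optical metric. Applying $\curl+\omega$ shows that the leading part of $J'$ is a positive multiple of $w^{-2}\phi\,\mathbf j$. Testing the second-order system against $e^{im\varphi}C_c^\infty(\R^2_Y)$ now gives the differential equation in \eqref{eq.limit}.

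As a problem for $(\tilde u,\mu)$, \eqref{eq.limit} is a small perturbation of the case $H=0$, $\beta=0$, $e=e_*$. That case is uniquely solvable, because $u_*$ is a simple ground state and $\int\phi u_*>0$. Hence $I\lesssim|\int E\wedge J|/c_J$ for large $m$. This proves unique solvability, and the convergence in $L^2$.

For the $L^8$-bound, use elliptic estimates on balls of radius $1/m$. They bound $|f|$ by its $L^2$-average on such a ball, plus $O(\sigma|\mu|)$. The averages of $f'$ are bounded in every $L^q(dY\,d\varphi)$ with $2\le q<\infty$, by the planar Sobolev inequality. Those of $f''$ are $O(\sigma^{1/2})$ in $L^2$, and are $O(1)$ in $L^\infty$ by periodicity. Interpolation gives convergence in $L^8$, with a weight $e^{c|Y|}$. This proves (1) and (2), and it shows that $\mathsf c\le m^2$.

By \eqref{eq.small} and the Agmon estimate, $|\mc P(3)|\lesssim e^{-c/w}$. The integral in \eqref{eq.flux} over $r\le3$ is comparable to $w^2$. This gives (3).

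If $\im\mu\ge-v$, then $\mc P(3)\le Cv$, so \eqref{eq.decay} holds. For $\varrho\le2R$, elliptic estimates lose only a fixed power of $m\varrho$. So \eqref{eq.outer} follows there from \eqref{eq.decay}, \eqref{eq.small}, and the Agmon estimate. Taking $\varrho=R$ and $q=1/\iota$ gives $\mathsf cA^2\le v^{1-\delta/2}$, since $\iota$ is small.

For $\varrho\ge2R$ and $n\ge4$, use the first estimate of Lemma \ref{thm.far}, together with $2\gamma_{n-1}+\delta\le\delta_n$ and $\varrho\lesssim1/v$. For $n=3$, note that $Q[F]$ is a multiple of $|f_+|^2\,(dT-d|X|)^2$, up to terms with a factor $f_0$, $f_-$, or $h$. The other two estimates of Lemma \ref{thm.far} then apply.
\end{proof}

\section{Estimates for the Metric}\label{sec.metric}

\begin{lemma}\label{thm.linear}
Let $\sigma^{1/8}\le\alpha\le e^{-2\kappa}$ and $\mathsf w=\alpha e^{\kappa s}+d^{1/2}$. Suppose a source $\mc S$ satisfies \eqref{eq.outer} with right-hand side $1$. Suppose also that in $r\le20$ we have $e^{2\nu}\bar{\mc S}=\dv P+S$, with
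\begin{equation}\label{eq.src}
d^2[\mc S]\le\mathsf w+w/d,\qquad d^2[\bar{\mc S}]+d[P]+\sum_{d'\le d}d'^2[S]\le\mathsf w,
\end{equation}
where the sum is dyadic. Then \eqref{eq.E}, with this source, has a unique solution, and
\[ d|\partial h'|\lesssim\mathsf w,\qquad d^2[\partial^2h']\lesssim\mathsf w+w/d\qquad(r\le10), \]
while $|\mathsf C|\lesssim v^{1-\delta}$ and $\|h'\|_{n,\varrho}\lesssim\varrho^{-1+\delta_n}$ for $2\le n\le9$ and $\varrho\ge n$.
\end{lemma}

\begin{proof}
Let $M$ be the best constant in the asserted bounds, omitting the one for $[\partial^2h']$. Put $M'=1+(C_\kappa\epsilon+o(1))M$. It suffices to show $M\lesssim M'$.

Interior estimates give $d^2[\partial^2h']\lesssim(1+M)\mathsf w+w/d$. The tensor $h'-\bar h'$ has period $\pi/m$ and mean zero in $\varphi$. Morrey's inequality therefore gains a factor $(md)^{-1/4}\lesssim\sigma^{1/8}$, so that
\[ d|\partial(h'-\bar h')|\lesssim M'\mathsf w,\qquad\|h'-\bar h'\|_{0,\varrho}\lesssim M'\varrho^{-1+\delta}. \]

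Multiply the equation by $e^{2\nu}$ and average it. On axisymmetric tensors, $e^{2\nu}g_0^{ij}\partial_{ij}$ differs from $\Delta$ by lower-order terms with coefficients $O(\sigma d^{-1/2})$. Write the term $e^{2\nu}(g^{ij}-g_0^{ij})\partial_{ij}h'$ as
\[ \dv O(C_\kappa\epsilon|\partial h'|)+O\bigl(C_\kappa\epsilon(1+\sigma/d)+K\sigma d^{-1/2}\bigr)|\partial h'|. \]
The connection of $\eta_p$ contributes lower-order terms with coefficients $O(|p|)$, supported in $|y|\le1/2$. Since $\sigma\sum_{d'\le d}\mathsf w\lesssim\mathsf w$, the tensor $\Box_\eta\bar h'-\mc L_{\vartheta_{\mathsf C}}\eta$ obeys the second bound in \eqref{eq.src}, with $M'\mathsf w$ in place of $\mathsf w$. Here we also used $|g-g_0|\,w/d\lesssim\sigma$. For $\varrho\ge3$, its $\|\cdot\|_{1,\varrho}$-norm is $O(M'\varrho^{-3+\delta})$.

The Newtonian potential $u$ of an axisymmetric source $\dv P+S$ near the ring satisfies the planar estimate
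\[ d[\partial u]\lesssim\sum_{d'}\min\Bigl(\frac d{d'},\frac{d'}d\Bigr)d'[P]+\sum_{d'}\min\Bigl(1,\frac d{d'}\Bigr)d'^2[S]. \]
This follows from the kernel bounds, and from the Calder\'on-Zygmund inequality when $d'\simeq d$. As $\mathsf w$ increases and $d^{-1/2}\mathsf w$ decreases, the right side is $O(M'\mathsf w)$. Subtract this potential, cut off, and apply Lemma \ref{thm.fred}(3) to the rest. We obtain
\[ d[\partial\bar h']\lesssim M'\mathsf w,\qquad\|\bar h'\|_{0,\varrho}\lesssim M'\varrho^{-1+\delta},\qquad|\mathsf C|\lesssim M'v^{1-\delta}. \]
Interior estimates for the averaged equation make the first bound pointwise. The higher outer norms follow from elliptic estimates and Lemma \ref{thm.fred}(1).
\end{proof}

\begin{proposition}\label{thm.metric}
Suppose $\im\mu\ge-v$. Then the solution $h'$ of \eqref{eq.E} satisfies \eqref{eq.A2}, with an absolute constant in place of $K$, and
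\begin{equation}\label{eq.gain}
\langle h'\rangle\le\tfrac12\langle h\rangle+C(\mathsf q+\sigma^{1/8}).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq.ric} and the remarks after it, if $h=0$ then
\[ e^{2\nu}\mc S=-2e^{2\nu}(Q-Q_0)+\dv O(\sigma^2/d)+O(\sigma^2w/d^3+\sigma/d), \]
where the divergence term is itself $O(\sigma^2/d^2)$. The term $O(\sigma/d)$ accounts for the curvature of the ring and for $v$.

For general $h$, the additional terms are a contribution $O(\sigma/d)$ from $\eta_p$, together with
\[ \dv O\Bigl(|g-g_0|\frac\sigma d\Bigr)+O\Bigl(|g-g_0|\frac{\sigma^2}{d^2}+|\partial h|\frac\sigma d+|\partial h|^2\Bigr). \]
The divergence term comes from $(g^{ij}-g_0^{ij})\partial_{ij}g_0=O(|g-g_0|\sigma/d^2)$.

Now use \eqref{eq.A1}, \eqref{eq.close}, and the inequality $\sigma\sum_{d'\le d}e^{\kappa s}\lesssim\kappa^{-1}e^{\kappa s}$. They show that a fixed multiple of $\mc S/\sigma$ satisfies \eqref{eq.src} with
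\[ \alpha=\kappa^{-1}\langle h\rangle+\mathsf q+\sigma^{1/8}. \]
In $r\ge2$, we have $\mc S=-2Q+O(|\partial h|^2)$, and \eqref{eq.outer} applies. Lemma \ref{thm.linear} gives $d|\partial h'|\le C\sigma(\alpha e^{\kappa s}+d^{1/2})$. The result follows if $\kappa\ge2C$ and $K\ge C$.
\end{proof}

\section{The Self-Similar Solution}\label{sec.fixed}

\subsection{The Fixed Point}

Let $\tau$ be a continuous function of $\im\mu/v$ with values in $[0,1]$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Let $\theta$ be the largest number in $[0,\tau]$ for which $\theta h'$ satisfies \eqref{eq.A1}. Extend $h'$ beyond $r=4/v$ by a fixed radial extension operator in the variable $vx$. Consider the map
\[ (h,\Lambda,e,\beta,v)\mapsto\Bigl(\theta h',\ \Lambda+\beta,\ e+\re\mu,\ \beta+\sigma^{-1}\!\!\int\chi(Y)Q_{TT}\,dx,\ v-\im\mu\Bigr), \]
where each scalar entry is projected onto its admissible interval. By Proposition \ref{thm.metric}, this is a continuous map of the admissible set into itself. By Schauder's theorem, it has a fixed point.

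First-order perturbation theory in \eqref{eq.limit} gives, with positive constants $c$ and $c'$,
\[ \mu=c(e_*-e)+O(\epsilon+\epsilon_1^2),\qquad\int\chi u^2=-c'\beta+O(\epsilon+\epsilon_1^2). \]
So the map moves $e$ and $\beta$ inward at their endpoints. By Proposition \ref{thm.maxwell}(3), it also moves $v$ inward at $m^{-N}$. Hence, at a fixed point,
\begin{equation}\label{eq.fp}
\re\mu=0,\qquad\int\chi Q_{TT}=0,\qquad\im\mu\ge0,\qquad\im\mu=0\ \text{ if }v>v_0.
\end{equation}
In particular, $\tau=1$.

Take any sequence of fixed points with $m\to\infty$. Since $h=\theta h'$, the limit of \eqref{eq.E} at the scale $w$ is
\[ \Delta H=-2\pi\theta\bigl((u^2-u_*^2)L_+^\flat\otimes L_+^\flat+(\check u^2-u_*^2)L_-^\flat\otimes L_-^\flat\bigr). \]
We have $L_-^\flat(L_+)=-2$, and $\nabla H\to0$ at infinity. Therefore
\[ -\tfrac14H(L_+,L_+)=\theta\log*(\check u^2-u_*^2)+\text{const}. \]
The limit of $\mu$ is real, because \eqref{eq.limit} has real coefficients. So it vanishes, by \eqref{eq.fp}. Lemma \ref{thm.ground} now gives $u=u_*$, and hence $\mathsf q=o(1)$.

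Since $\langle h\rangle\le\langle h'\rangle$, \eqref{eq.gain} gives $\langle h'\rangle=o(1)$. Thus, for large $m$, every fixed point has $\theta=1$ and solves \eqref{eq.red}. Moreover, $\langle h\rangle+|p|=o(1)$.

\subsection{The Geon Must Leak}

Fix a large $m$. We claim that $v>v_0$ once $v_0$ is small enough, so that $\mu=0$ by \eqref{eq.fp}.

Otherwise, there are fixed points with $v\to0$. A subsequence converges to a stationary metric on $\R\times\R^3$ and a solution $F$ of \eqref{eq.M}. Both are smooth by ellipticity. By \eqref{eq.decay}, $\Psi=e^{i\omega\zeta}f$ decays faster than any power of $r$. For large $r$, it satisfies
\[ \mathsf P\Psi=O(r^{-1.9})(|\Psi|+|\partial\Psi|). \]
Here $\mathsf P$ is a symmetric scalar operator, equal to $\Delta+\omega^2$ up to coefficients which are $O(r^{-0.9})$ together with their first few $\partial_b$-derivatives.

Work on the cylinder with variable $\log r$, and let $\psi=b(\log r+r^{-1/2})$, with $b$ large. Split $e^\psi r^{5/2}\mathsf Pr^{-1/2}e^{-\psi}$ into its symmetric and skew parts. In the flat case, their commutator has symbol
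\[ 4\psi''(\varsigma^2+\psi'^2)+4\psi'\omega^2r^2, \]
where $\varsigma$ is dual to $\log r$, and primes are derivatives in $\log r$. The symmetric part controls the angular derivatives. The perturbation adds to the commutator $O(br^{-0.9})$ times a quadratic expression in the frequencies, $b$, and $r$. It is absorbed for large $r$, because $\psi''\simeq br^{-1/2}$. Thus rapidly decaying $u$ supported in $r\ge r_0$ satisfy, in $L^2(r^{-2}dx)$,
\[ b\,\bigl\|r^{-1/4}e^\psi(r\partial u,\,bu,\,ru)\bigr\|^2\lesssim\|e^\psi r^2\mathsf Pu\|^2. \]
Apply this to $\Psi$, cut off, and let $b\to\infty$. We find that $\Psi=0$ for large $r$.

Unique continuation for elliptic systems with scalar principal part then gives $F=0$ outside the support of $J$. This is impossible, since $E$ is close to $u_*\mathbf j$ and $u_*>0$ everywhere. The claim follows.

\subsection{The Gauge Condition and the Balance of Forces}

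Now $\mu=0$, so $Q$ is divergence-free and trace-free for $\hat g$. Let $W$ be a vector field with compact support in $x$, homogeneous of the degree that makes the integrand below independent of $t$. Define
\[ \mathsf B(\Xi,W)=\int\Bigl(\tfrac14\langle\mc L_\Xi g,\mc L_Wg\rangle-\tfrac12\dv\Xi\,\dv W\Bigr)\sqrt{|g|}\,dx. \]
The Bianchi identity and \eqref{eq.red} give
\begin{equation}\label{eq.bianchi}
\mathsf B(\Xi,W)=-2\beta\sigma e^{-2\Lambda}\!\int Q^{TT}\,W\chi\,\sqrt{|g|}\,dx+O(|\beta|\sigma)\int_{|Y|\le C}|Q|\Bigl(|\partial W|+\frac\sigma w|W|\Bigr).
\end{equation}
Put $\mathsf f=\beta\sigma^2/w$. Since $\sigma\log(1/w)\le1.1$, we have the Hardy inequalities
\begin{equation}\label{eq.hardy}
\int_{r\le20}\Bigl(\frac1d+\frac{\sigma^2}{d^2}+\frac{\sigma w}{d^3}\Bigr)|W|^2\lesssim\int|\partial W|^2.
\end{equation}
So the right side of \eqref{eq.bianchi} is $O(\sigma^{-1/2}|\mathsf f|)\|\partial W\|_{L^2}$.

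\begin{lemma}\label{thm.gauge}
We have $\|\Xi\|_{H^1(r\le20)}\lesssim\sigma^{-1/2}|\mathsf f|$. If $\beta=0$, then $\Xi\equiv0$.
\end{lemma}

\begin{proof}
For the static metric $g_0$ with $v=0$, the time and space components decouple. For $W=a\partial_T$, we have $2\mathsf B(W,W)=-\int e^{2V}|da|^2$. For spatial $W$,
\[ 2\mathsf B(W,W)=\int\bigl(|\nabla^{g_0}W|^2-\ric(W,W)\bigr). \]
By Kato's inequality and \eqref{eq.hardy}, the first term controls $\|\partial W\|_{L^2}^2$.

The Ricci term is $o(1)\|\partial W\|_{L^2}^2$. For the components $R_{ab}$, this follows from \eqref{eq.ric} and \eqref{eq.hardy}, after integrating the divergence by parts. For $R^\varphi_\varphi=O(\sigma/d^2)$, note that $\ol{W^\varphi}$ is odd in $z$, while the other modes of $W^\varphi$ have frequency at least $2m$. Hence $\|W^\varphi/d\|_{L^2}\lesssim\|\partial W\|_{L^2}$ near the ring.

So $\mathsf B$ is coercive once we reverse the sign of the time component in its second argument. By \eqref{eq.hardy} and $\langle h\rangle+|p|=o(1)$, this remains true for $g$ on any fixed ball, with a constant independent of the ball.

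In $r\ge2$, we have $\Box_g\Xi+\ric(\Xi)=0$. Cutting off and applying Lemma \ref{thm.fred}(1) and (3), we get
\[ \|\Xi\|_{1,\varrho}\lesssim\varrho^{-1+\delta}\|\Xi\|_{L^2(r\le20)},\qquad\varrho\ge20. \]
Now test \eqref{eq.bianchi} with $\Xi$, with its time component reversed, cut off at a large fixed radius $R_1$. The cutoff error is $O(R_1^{-1+2\delta})\|\Xi\|^2_{L^2(r\le20)}$, and it is absorbed. Both claims follow.
\end{proof}

\begin{lemma}\label{thm.force}
There are constants $c,c'\simeq1$ such that $(c+o(1))\mathsf f=c'\sigma(1-\Lambda)+o(\sigma)$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\Lambda$ converges. Away from the ring, $(g-\eta_p)/\sigma$ converges in $C^2_{loc}$ to a decaying harmonic tensor $\mathsf k$. Since $\langle h\rangle\to0$, the limit of $h/\sigma$ is bounded. So the singular part of $\mathsf k$ comes from $g_0$:
\[ \Delta\mathsf k=-4\pi\bigl(dT^2+d\varphi^2+\Lambda|dy|^2\bigr)\delta_{y=0}. \]
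The trace reversal of the tensor in parentheses is $(1+\Lambda)dT^2+(1-\Lambda)d\varphi^2$. Taking the divergence, we find that $\Xi_\infty=\lim\Xi/\sigma$ satisfies $\Delta\Xi_\infty=4\pi(1-\Lambda)\partial_\rho\,\delta_{y=0}$. Hence
\begin{equation}\label{eq.xi}
\Xi_\infty^\rho=2(1-\Lambda)\log|y|+O(1)+o(1)\quad\text{as }y\to0,
\end{equation}
where the $O(1)$ term is constant. Also $|\partial\Xi_\infty|\lesssim1/|y|$.

Let $d_1\to0$ so slowly that this convergence, with first derivatives, persists on $\{d\simeq d_1\}$. Use the test field $W=\chi_1e^{-2\nu}\partial_\rho$, where $\chi_1=\chi_0(|y|/d_1)$. Since $\int u_*^2\partial_1\chi>0$, the right side of \eqref{eq.bianchi} is $-(c+o(1))\mathsf f$.

On the left side, work in cylindrical coordinates and replace $g$ with $g_1$. On the support of $W$,
\[ g-g_1=o(1),\qquad\partial(g-g_1)=\partial\eta_p+o(\sigma)/d,\qquad|\Xi|=o(\sigma)/d. \]
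Integrate by parts in the terms containing $\partial\eta_p\cdot\partial\Xi$. By the last bound and \eqref{eq.xi}, all terms containing $\partial\eta_p$ are then $o(\sigma)$. The other errors are $o(\sigma)$ where a derivative falls on $\chi_1$. Elsewhere, by Lemma \ref{thm.gauge} and \eqref{eq.hardy}, they are
\[ o(1)\,\|\sigma/d\|_{L^2}\|\Xi\|_{H^1}=o(|\mathsf f|). \]

For $g_1$, the field $W_1=e^{-2\nu}\partial_\rho$ is the gradient of the harmonic function $y_1$. Hence $(\Box+\ric)W_1=2\ric(W_1)$. By \eqref{eq.ric}, this contributes $o(|\mathsf f|)+o(\sigma)$. What remains is
\[ -\tfrac12\int\Xi^\rho\,\Delta\chi_1\,dy\,d\varphi+o(\sigma)=-4\pi^2\sigma(1-\Lambda)+o(\sigma).\qedhere \]
\end{proof}

\subsection{Completion of the Proof of Theorems \ref{thm.main} and \ref{thm.ss}}

By Lemma \ref{thm.force}, a fixed point with $\Lambda=0.9$ would have $\beta>0$, and one with $\Lambda=1.1$ would have $\beta<0$. Neither is fixed by $\Lambda\mapsto\Lambda+\beta$. So $\Lambda$ is interior, and therefore $\beta=0$. Lemma \ref{thm.gauge} gives $\Xi=0$. Thus $(g,\mathsf c^{1/2}\re F)$ solves the E-M equations.

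The solution is smooth for $vr\le1/3$ by ellipticity. Suppose $g\in H^n$ and $F\in H^{n-1}$ on the remaining region, with $n\ge9$. Then $(\partial^ng,\mathsf c^{1/2}\partial^{n-1}F)$, cut off to $vr\ge1/4$, solves a linear symmetric hyperbolic system with source in $H^1$. Its lower-order coefficients are Lipschitz, and have size $o(1)\,n$ at unit scale. Its degree has real part $-n$. As in Lemma \ref{thm.fred}, its Duhamel series converges in $H^1$. By induction, $g$ and $F$ are smooth. This proves Theorem \ref{thm.main}.

The scalar $R^{\alpha\beta}R_{\alpha\beta}$ is homogeneous of degree $-4$, and it is a positive multiple of $|F^{\alpha\beta}F_{\alpha\beta}|^2$. It is nonzero somewhere in the core, because $E$ is close to the real form $u_*\mathbf j$. The dilation orbit through such a point is the curve required in Theorem \ref{thm.ss}. \qed

\section{Breakdown of the CMC Foliation}

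We now prove Theorem \ref{thm.cmc}. Write $\Theta=-\trace k$ for the expansion of a spacelike hypersurface. Rescale the solution so that $p_0=0$, and absorb $\mathsf c^{1/2}$ into $F$. By \eqref{eq.A2}, Lemma \ref{thm.far}, and Proposition \ref{thm.maxwell}(4), we have on compact subsets of $\mc M\cap\{X\ne0\}$
\begin{equation}\label{eq.macro}
\|g-\eta\|_{C^7}\lesssim v^{0.99},\qquad\|e^{i\omega t}F\|_{C^6}\lesssim v^{0.49}.
\end{equation}
From the form of $g_0$, we also have $g^{-1}(dT,dT)\le-1+o(1)$ everywhere, and causal curves satisfy $|dX|\le(1+o(1))|dT|$.

\subsection{Compact Initial Data}

Let $(\Sigma,\gamma)$ be the hyperbolic manifold. The Milne spacetime $-d\tau^2+\tau^2\gamma$ is flat. Fix $a>0$ small compared with $1$ and with the injectivity radius, and fix $0<b\ll a^2$. In local Minkowski coordinates on $|X|\le6a$, we may take the slice $\{\tau=1\}$ to be the graph of
\[ T_0=\sqrt{1+|X|^2}-1-b, \]
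which passes below $O$. Constants may now depend on $\Sigma$, $a$, and $b$.

On this graph, interpolate in $4a\le|X|\le5a$ between the data induced by $g$ and the Milne data. Since $F=d\mathsf a$ with $\mathsf a=i\lambda^{-1}F(\partial_t,\cdot)$, cutting off $\mathsf a$ preserves both Maxwell constraints for any metric. The energy and momentum densities do not see the phase $e^{-i\omega t}$. By \eqref{eq.macro}, the Einstein constraints hold up to an error $O(v^{0.98})$ in $C^4$, supported in the annulus.

We use the local deformation theorem of Corvino and Schoen \cite[Thm.~2]{cs}; see also \cite{cd}. On a smooth domain without Killing initial data, the linearized constraint map has a bounded right inverse between spaces of tensors that vanish exponentially at the boundary. This holds uniformly for nearby data. Iteration then removes any small compactly supported error by a smooth correction of comparable size, supported in the closed domain.

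We apply this on $\Sigma\setminus\{|X|\le3a\}$. Killing initial data for Milne on this domain would give a Minkowski Killing field invariant under the lattice $\pi_1(\Sigma)$, and only zero is invariant. The Maxwell densities depend on the metric algebraically, with small coefficients, so they do not affect the iteration.

We obtain smooth E-M data on a slice $\Sigma_0\cong\Sigma$. They agree with the self-similar data on $|X|\le3a$, and their gravitational part is $O(v^{0.9})$-close to Milne in $C^4\times C^3$. Let $M$ be their maximal development. It contains the domain of dependence in $\mc M$ of the ball $|X|\le3a$.

\subsection{A CMC Slice}

By Gerhardt's theorem \cite{ger}, it suffices to find two compact spacelike Cauchy hypersurfaces in $M$, the earlier with $\Theta>3$ and the later with $\Theta<3$. There is then a smooth one with $\Theta\equiv3$ between them.

Away from $X=0$, rescale the data to the length $v^{2/3}$. The $H^3$-norm of $F$ on unit balls becomes $O(m^3v^{0.49+2/3-1})=o(1)$. By local existence, $M$ contains a slab of thickness comparable to $v^{2/3}$, with curvature $O(v^{-4/3})$. So the hypersurfaces at distance $v^{0.8}$ to the past and future of $\Sigma_0$ are smooth there. The Raychaudhuri inequality $\Theta'\le-\Theta^2/3$ shows that they have $\Theta\ge3+v^{0.8}$ and $\Theta\le3-v^{0.8}$, respectively.

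In $|X|\le a$, we use instead the hypersurfaces
\[ \tau=1\mp v^{0.8}\pm e^{-vt}\mathsf b(x),\qquad\mathsf b=c_1\bigl(\langle r\rangle^{2\delta}+c_2\chi_0d\bigr), \]
with small constants $c_1,c_2>0$. In the variable $x$, the trace of $\partial^2\mathsf b$ with respect to the induced metric is at least $c/d$ for $r\le10$. It is at least $cr^{-2+2\delta}$ for $10\le r\le c/v$. This dominates the Christoffel symbols, which are $o(1)/d$ and $O(\sigma r^{-2+\delta})$ in these regions. So $\pm(\Theta-3)\ge v^{0.8}$ there.

For $r\ge c/v$, the same inequality holds, because all corrections to the Milne slices $\tau=1\mp v^{0.8}$ are $O(v^{0.9})$ in $C^2$. For the same reason, we can join the two constructions in $a\le|X|\le2a$. Hence $M$ is the maximal development of smooth data with $\trace k\equiv-3$.

\subsection{Completion of the Proof of Theorem \ref{thm.cmc}}

Define $T_1(\varrho)$, with $\varrho=|X|$, by
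\[ T_1(0)=0,\qquad\frac{T_1'}{\sqrt{1-T_1'^2}}=\frac\varrho3+\frac1{\sqrt3}\,\frac{b^2}{b^2+\varrho^2}. \]
Its graph is asymptotic at $O$ to the cone $T=|X|/2$. Its expansion in flat space is
\[ 1+\frac{2b^4}{\sqrt3\,\varrho\,(b^2+\varrho^2)^2}. \]
By \eqref{eq.macro} and homogeneity, the graph has $\Theta\ge1/2$ for $g$. Also $T_1<T_0$ at $\varrho=a$.

Let $S\subset M$ be the graph of $\max(T_0,T_1)$ over $0<\varrho\le a$, together with the part of $\Sigma_0$ where $\varrho\ge a$. Then $S\cup\{O\}$ is compact. Each point of $S$ lies on a smooth local hypersurface with $\Theta\ge1/2$ contained in $J^-(S)$.

Let $\Sigma'$ be a spacelike Cauchy hypersurface of $M$. The curve of Theorem \ref{thm.ss} is future inextendible in $M$ and lies in $I^-(S)$. So the Lorentzian distance $\mc D$ from $\Sigma'$ to $S$ is positive. Moreover, $\Sigma'$ avoids a neighborhood of $O$. Otherwise, that curve would lie in the causal past of a point of $\Sigma'$, contrary to global hyperbolicity.

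We claim that $\mc D$ is attained. Take timelike curves from $\Sigma'$ to points $q_j\in S$, with lengths tending to $\mc D$, and suppose $q_j\to O$. For a small fixed $\varepsilon>0$, each curve crosses $\{T=-\varepsilon\}$ at a point $q_j'$ near $O$. Its length after $q_j'$ is at most $1.05\,\varepsilon$ for large $j$, while its length before $q_j'$ is bounded.

Now leave $q_j'$ radially outward with coordinate speed $1/2$, moving more slowly within the thin tube $r\le10$. In flat space, such a curve needs proper time at least $\frac{\sqrt3}2\cdot\frac43\,\varepsilon>1.15\,\varepsilon$ to reach the cone $T=|X|/2$. So it reaches $S$ after proper time at least $1.1\,\varepsilon$. This contradicts the maximality of the sequence, and the claim follows.

Thus a maximizing geodesic runs from some $q'\in\Sigma'$ to a smooth hypersurface with $\Theta\ge1/2$. The Maxwell field satisfies the strong energy condition, so the second variation formula gives $\Theta_{\Sigma'}(q')\ge1/2$. This is the first assertion of Theorem \ref{thm.cmc}.

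Any continuation of the CMC foliation is a globally hyperbolic development of the same data, and hence embeds in $M$. It therefore has no leaf with $\trace k>-1/2$. \qed

\begin{remark}
Let $t_1$ be the time at which this foliation ends. By the breakdown criterion of \cite{shao}, one of $k$, $F$, and the gradient of the logarithm of the lapse is unbounded as the time approaches $t_1$. So the hypothesis of that criterion cannot be derived a priori for E-M spacetimes.
\end{remark}

\end{document}
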